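\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\rk}{\operatorname{rank}}
\def\endproof{{\hfill $\square$}\medskip}

\begin{document}
\title{Quotients that determine their group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be a faithful $3$-large representation of a complex reductive group $G$. We show that, among such representations, the completed local ring of the quotient $\Spec\C[V]^G$ at the origin determines both $G$ and $V$. Moreover, every biholomorphism between two such quotients lifts to an equivariant biholomorphism of the representations. The number $3$ cannot be lowered. We also lift all graded isomorphisms between the Hamiltonian reductions of the cotangent bundles. As a corollary, at a point of a proper action with $3$-large slice, the orbit space, the reduced cotangent bundle and the slice representation determine one another.
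\end{abstract}

\section{Introduction}

Let $G\subseteq GL(V)$ be a complex reductive group, possibly disconnected, with Lie algebra $\g$ and quotient map $\pi:V\to Q(V):=\Spec\C[V]^G$. Write $V^\circ$ for the set of vectors with closed orbit and trivial stabilizer. The representation is called \emph{$k$-large} if
\begin{eqnarray}
\dim (V\setminus V^\circ)&\le&\dim V-k,\label{L1}\\
\dim\{(v,\xi)\in V\times\g\,|\ \xi\neq0,\ \xi v=0\}&\le&\dim V-k.\label{L2}
\end{eqnarray}
For faithful representations and $k\ge2$ this is the notion introduced by Schwarz (\cite{S1}; see Corollary 7.7 there). It describes the typical situation. For instance, fix a connected semisimple group and consider the representations on whose irreducible summands it acts with finite kernel. All but finitely many of them are $3$-large (\cite{HSS1}, Theorem 3.6). We call $(V,G)$ and $(V',G')$ \emph{equivalent} if some linear isomorphism $V\to V'$ conjugates $G$ onto $G'$.

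A quotient can forget almost everything about the action. Polar actions are the basic example. By the Chevalley Restriction Theorem \cite{PT}, the orbit space of a polar action is diffeomorphic to the quotient of a section by a discrete group. Chen and Ou \cite{CO} proved that the two reduced cotangent bundles are isomorphic as well. In this paper we show that for $3$-large representations nothing is forgotten.

The questions are whether $Q(V)$ determines $(V,G)$, and whether isomorphisms of quotients lift. For finite groups without reflections this was settled by Prill \cite{P}. Kuttler \cite{K} lifted the automorphisms of $Q(V)$ when $V$ is a sum of sufficiently many copies of the adjoint representation. Schwarz \cite{S2} reduced the lifting of automorphisms to the graded case, and solved it for tori and for classes of representations containing the adjoint representation. As far as we know, no general answer was available for nonabelian groups.

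Our tool for passing to the graded case is the cotangent bundle $T^*V=V\oplus V^*$, with its moment map and shell
$$\mu(v,\alpha)(\xi)=\alpha(\xi v),\qquad N=\mu^{-1}(0).$$
The Hamiltonian reduction is $Q(N):=\Spec\C[N]^G$. Both $Q(V)$ and $Q(N)$ are graded by the degree of polynomials. The functions on $Q(N)$ are the symbols of differential operators on $Q(V)$ (see \cite{S1}, \cite{FL}), and this has the following consequence. For automorphisms, the idea is due to Schwarz \cite{S2}.

\begin{proposition}\label{filtration}
Let $(V,G)$ and $(V',G')$ be $3$-large. Any isomorphism between the completed local rings of $Q(V)$ and $Q(V')$ at the origins preserves the filtrations by degree. In particular it induces a graded isomorphism $Q(V)\to Q(V')$.
\end{proposition}

Here is our main result.

\begin{theorem}\label{main}
Let $(V,G)$ and $(V',G')$ be $3$-large.

(a) Every graded isomorphism $Q(V)\to Q(V')$ is induced by an equivalence of representations. Hence the representations are equivalent as soon as the completed local rings at the origins are isomorphic.

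(b) For every biholomorphism $\phi:Q(V)\to Q(V')$ there are an isomorphism $\sigma:G\to G'$ and a biholomorphism $\Phi:V\to V'$ such that
$$\pi'\circ\Phi=\phi\circ\pi,\qquad \Phi(gv)=\sigma(g)\Phi(v).$$
\end{theorem}

No relation between $G$ and $G'$ is assumed. Taking $V=V'$, we see that the group of graded automorphisms of $Q(V)$ is $N_{GL(V)}(G)/G$. The theorem is false for $2$-large representations, even if (\ref{L1}) holds with arbitrarily large $k$; see the end of section 3.

The same method applies to Hamiltonian reductions.

\begin{theorem}\label{shell}
Let $(V,G)$ and $(V',G')$ be $3$-large. Every graded isomorphism of varieties $Q(N)\to Q(N')$ is induced by a linear isomorphism $T^*V\to T^*V'$ which maps $N$ onto $N'$ and conjugates $G$ onto $G'$.
\end{theorem}

The isomorphism need not preserve Poisson brackets. When the identity components of $G$ and $G'$ are tori, such a theorem was proved by Herbig, Schwarz and Seaton \cite{HSS2}. In that case they need less largeness, and they do not assume that the isomorphism is graded.

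We now turn to a Lie group $L$ acting properly on a manifold $X$. The orbit space $X/L$ and the symplectic reduction $T^*X\sslash L$ at level zero carry smooth structures, given by the restrictions of invariant smooth functions \cite{SL}. The work of Chen and Ou was motivated by the following conjecture of Lerman, Montgomery and Sjamaar (\cite{LMS}, Conjecture 3.7).

\begin{conjecture}\label{conj}
If $X/L$ and $X'/L'$ are diffeomorphic, then $T^*X\sslash L$ and $T^*X'\sslash L'$ are isomorphic as stratified symplectic spaces.
\end{conjecture}

For $x\in X$ let $S_x=T_xX/T_x(Lx)$, and let $K_x$ be the image of the stabilizer of $x$ in $GL(S_x)$. We say that $x$ is $3$-large if the complexification of $(S_x,K_x)$ is. At such points the conjecture holds locally for a strong reason, and so does its converse.

\begin{corollary}\label{real}
Let $x\in X$ and $x'\in X'$ be $3$-large points. The following are equivalent.

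(i) The germs of $X/L$ at $[x]$ and of $X'/L'$ at $[x']$ are diffeomorphic.

(ii) The germs of $T^*X\sslash L$ at $[0_x]$ and of $T^*X'\sslash L'$ at $[0_{x'}]$ are diffeomorphic.

(iii) The germs in (ii) are isomorphic as stratified symplectic spaces.

(iv) The real representations $(S_x,K_x)$ and $(S_{x'},K_{x'})$ are equivalent.
\end{corollary}

All the proofs are given in section 3. A graded isomorphism pulls the second quotient map back to a principal bundle on a big open subset of $\PP(V)$, and lifting means trivializing this bundle. We show that it is semistable, because covariants have nonnegative degree. Computing the tangent bundle of the quotient in two ways gives a linear relation among its second Chern classes. The coefficients are positive for $3$-large representations, so Bogomolov's inequality forces these classes to vanish. The theorems of Donaldson and Simpson then make the bundle trivial.

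\section{Free orbits in $V$ and in the shell}

In this section $(V,G)$ is $3$-large, $n=\dim V$ and $m=\dim G$. We treat two cases at once:
$$Y=U=V,\qquad\mbox{or}\qquad Y=N\subseteq U=T^*V.$$
Let $\pi:Y\to Q=\Spec\C[Y]^G$ be the quotient map. Let $Y^\circ$ be the set of points of $Y$ with closed orbit and trivial stabilizer, and put $Q^\circ=\pi(Y^\circ)$. By Luna's slice theorem \cite{L}, $Q^\circ$ is open, $Y^\circ=\pi^{-1}(Q^\circ)$, and $Y^\circ\to Q^\circ$ is a principal $G$-bundle. The slice representations of $V$ at closed orbits are again faithful and $3$-large (\cite{S1}, Remarks 9.6).

The next lemma collects known facts; compare \cite{S1}, \cite{HS}, \cite{HSS1}.

\begin{lemma}\label{basic}
(a) $Y$ is a normal complete intersection, and the linear part of $\C[Y]$ is $U^*$.

(b) $Y^\circ$ is smooth and simply connected, its Picard group is trivial, and its complement has codimension at least $3$. Regular functions on $Y^\circ$ extend to $Y$, and the invertible ones are constant.

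(c) $Q^\circ$ is the smooth locus of $Q$.
\end{lemma}

{\bf Proof:} For $Y=V$, parts (a) and (b) are clear, and (c) is Theorem 9.12 of \cite{S1}.

Let $Y=N$. The fiber of $N\to V$ over $v$ has dimension $n-m+\dim\g_v$. By (\ref{L1}) and (\ref{L2}), the part of $N$ over $V\setminus V^\circ$ has dimension at most $2n-m-3$. The part $N_1$ over $V^\circ$ is a vector bundle of total dimension $2n-m$, and it lies in $N^\circ$. The map $\mu$ is a submersion along $N^\circ$. So the $m$ quadrics $\mu$ define a complete intersection which is smooth in codimension two, hence normal. The manifold $N^\circ$ contains $N_1$ with complement of codimension at least $3$, so it has the same fundamental group and Picard group as $V^\circ$. The rest of (a) and (b) follows from normality and the grading.

The variety $Q$ is normal, and its Poisson structure is symplectic on $Q^\circ$. A divisor in $Q\setminus Q^\circ$ would give a divisor in $N\setminus N^\circ$, so there is none. Hence the Poisson tensor is nondegenerate on the whole smooth locus of $Q$. On the other hand,
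$$Q\setminus Q^\circ=\pi\Big(\bigcup_{g\ne1}N\cap U^g\Big).$$
The Hamiltonian vector field of an invariant polynomial is tangent to $N$ and to every fixed space $U^g$. So the proper subvariety $Q\setminus Q^\circ$ is invariant under all Hamiltonian vector fields, and it cannot meet the smooth locus.
\endproof

\begin{lemma}\label{deck}
Let $A:U\to U$ be linear, with $A(Y)\subseteq Y$ and $\pi\circ A=\pi$ on $Y$. Then $A\in G$.
\end{lemma}

{\bf Proof:} There is a morphism $\gamma:Y^\circ\to G$ with $Ay=\gamma(y)y$. As $G$ is affine, $\gamma$ extends to $Y$. It is invariant under scaling, so it is constant. Finally, $Y$ spans $U$.
\endproof

Let $\g_j$ be a simple ideal of $\g$, and let $(e,h,f)$ be the $\mathfrak{sl}_2$-triple of its highest root. The Dynkin index of a representation $R$ of $\g_j$ is $\ell_j(R)=\frac12\mathrm{tr}_R(h^2)$. The following inequality is the decisive use of the number $3$.

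\begin{lemma}\label{index}
For every simple ideal $\g_j$ we have $\ell_j(V)>\ell_j(\g_j)$.
\end{lemma}

{\bf Proof:} The set in (\ref{L2}) contains a vector bundle of rank $n-\rk_V(e)$ over the adjoint orbit of $e$, which has dimension $\rk_{\g_j}(e)$. Thus
$$\rk_V(e)\ge\rk_{\g_j}(e)+3.$$
An irreducible $\mathfrak{sl}_2$-module of dimension $d$ contributes $d-1$ to the rank of $e$ and $d(d^2-1)/6\geq d-1$ to the index. Hence $\ell_j(V)\ge\rk_V(e)$. The module $\g_j$ has one summand of dimension $3$, and its other summands have dimension at most $2$. Hence $\ell_j(\g_j)=\rk_{\g_j}(e)+2$.
\endproof

\section{Lifting isomorphisms of quotients}

We begin with Proposition \ref{filtration}. We then prove Theorems \ref{main}(a) and \ref{shell} together, and deduce Theorem \ref{main}(b) and Corollary \ref{real}.

\medskip
{\bf Proof of Proposition \ref{filtration}:} Put $A=\C[V]^G$, $\hat A=\prod_jA_j$ and $F^d=\prod_{j\ge d}A_j$. It is enough to prove the intrinsic description
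\begin{equation}\label{diffpower}
F^d=\{f\in\hat A\,|\ (Df)(0)=0\mbox{ for all differential operators $D$ of order}<d\}.
\end{equation}

Let $D$ be a nonzero differential operator on $A$, of exact order $k$ and homogeneous of degree $r$. Its symbol is a nonzero regular function on $T^*Q(V)^\circ=N_1/G$, where $N_1$ is the part of $N$ over $V^\circ$. Its pullback to $N_1$ is homogeneous of degree $k$ in $\alpha$ and of degree $r+k$ in $v$. Since $N$ is normal and $N\setminus N_1$ has codimension at least $3$, this pullback is the restriction of a polynomial. Therefore $r\ge-k$.

A differential operator of order at most $k$ on $\hat A$ is continuous, and its homogeneous components are differential operators of order at most $k$ on $A$. So it maps $F^d$ into $F^{d-k}$. This gives one inclusion in (\ref{diffpower}).

Conversely, let $f$ have lowest term $f_j\ne0$ with $j<d$. Choose coordinates which are orthonormal for a Hermitian form invariant under a maximal compact subgroup. The constant coefficient operator $D=\bar f_j(\partial)$ is $G$-invariant, so it acts on $\hat A$ with order at most $j$. It satisfies $(Df)(0)>0$.
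\endproof

From now on $Y,Y'$ denote either $V,V'$ or $N,N'$, and $\phi:Q\to Q'$ is a graded isomorphism. By Lemma \ref{basic}(c), $\phi(Q^\circ)=Q'^\circ$. If one of the groups is trivial, then both quotients are smooth, so both groups are trivial and $\phi$ is linear. We may therefore assume that $0\notin Y^\circ$ and $0\notin Y'^\circ$. In particular $\dim Y,\dim Y'\ge3$.

We first dispose of the component group and the center. Let $G_1$ be the commutator subgroup of the identity component of $G$. It is connected and semisimple, and the identity component of $\Gamma=G/G_1$ is a torus $\Gamma^0$. Let $\pi_1:Y\to Q_1=\Spec\C[Y]^{G_1}$ be the quotient map.

\begin{lemma}\label{abelian}
The map $\phi$ lifts to a graded isomorphism $\phi_1:Q_1\to Q_1'$.
\end{lemma}

{\bf Proof:} By Lemma \ref{basic}(b), every principal $\Gamma'$-bundle on $Y^\circ$ is trivial, and every morphism $Y^\circ\to\Gamma'$ is constant. Apply the first statement to the pullback of $Y'^\circ/G_1'\to Q'^\circ$. We get a morphism $s:Y^\circ\to Y'^\circ/G'_1$ lying over $\phi\circ\pi$. By the second statement there are homomorphisms $\rho:G\to\Gamma'$ and $\nu:\C^*\to\Gamma'^0$ with
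$$s(gy)=\rho(g)s(y),\qquad s(ty)=\nu(t)\,t\,s(y).$$
The homomorphism $\rho$ is trivial on $G_1$. So $s$ extends to $Y$ and induces a morphism $\phi_1:Q_1\to Q_1'$.

The same construction for $\phi^{-1}$ gives a morphism in the other direction. The two composites are given by elements of $\Gamma$ and $\Gamma'$. Hence $\phi_1$ is an isomorphism, and $\rho$ identifies $\Gamma$ with $\Gamma'$. The point $\phi_1(0)$ is fixed by $\Gamma'$ and lies over the origin of $Q'$, so $\phi_1(0)=0$.

Suppose that $f\in\C[Q_1']$ is nonzero, of degree $d$ and of $\Gamma^0$-weight $\chi$. Then $\phi_1^*f$ has weight $\chi$ and degree $d+c$, where $c=\langle\chi,\nu\rangle$. We must show that $c=0$.

If $Y=V$, this follows from Proposition \ref{filtration}, since $(V,G_1)$ and $(V',G_1')$ are $3$-large.

Let $Y=N$. An invariant Hermitian form gives an antilinear involution of $V\oplus V^*$ which exchanges the summands, preserves $N$, and commutes with a maximal compact subgroup. So the set $\Lambda$ of pairs (degree, weight) occurring in $\C[Q_1]$ is invariant under $(d,\chi)\mapsto(d,-\chi)$. The same holds for $\Lambda'$. We obtain
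\begin{eqnarray*}
(d,\chi)\in\Lambda'&\Leftrightarrow&(d+c,\chi)\in\Lambda\ \Leftrightarrow\ (d+c,-\chi)\in\Lambda\\
&\Leftrightarrow&(d+2c,-\chi)\in\Lambda'\ \Leftrightarrow\ (d+2c,\chi)\in\Lambda'.
\end{eqnarray*}
If $c\neq0$, iteration produces a negative degree. So $c=0$.
\endproof

Now consider
$$\tilde E=\{(y,y')\in Y^\circ\times Y'^\circ\,|\ \phi_1\pi_1(y)=\pi_1'(y')\}.$$
It is a principal $G_1'$-bundle over $Y^\circ$ and a principal $G_1$-bundle over $Y'^\circ$. Since $\phi_1$ is graded, $\C^*$ acts on $\tilde E$ diagonally. We get a principal $G_1'$-bundle
$$E=\tilde E/\C^*\longrightarrow\PP^\circ=Y^\circ/\C^*\subseteq\PP(Y),$$
with a commuting action of $G_1$. By Lemma \ref{basic}, $\PP(Y)$ is a normal projective variety, the complement of $\PP^\circ$ has codimension at least $3$, and the Picard group of $\PP^\circ$ is generated by $\OO(1)$.

For a $G_1'$-module $R$, let $E(R)$ be the associated vector bundle. Its determinant is trivial because $G_1'$ is connected and semisimple. The sections of $E(R)(k)$ are the $G_1'$-equivariant morphisms $\tilde E\to R$ which are homogeneous of degree $k$. Let $\mathcal F_R$ be the reflexive extension of $E(R)$ to $\PP(Y)$. Semistability will always mean slope semistability with respect to $\OO(1)$.

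\begin{lemma}\label{semistable}
The sheaf $\mathcal F_R$ is semistable for every $R$.
\end{lemma}

{\bf Proof:} Suppose not, and let $\mathcal F$ be the maximal destabilizing subsheaf. Let $r$ be its rank. Then $\det\mathcal F=\OO(d)$ with $d>0$. The inclusion of $\mathcal F$ defines a nonzero section $\tau$ of $E(\Lambda^rR)(-d)$ over $\PP^\circ$, unique up to a scalar.

By uniqueness of the maximal destabilizing subsheaf, $G_1$ preserves $\mathcal F$ and hence the line $\C\tau$. As $G_1$ has no nontrivial characters, $\tau$ is invariant. So $\tau$ descends along $\tilde E\to Y'^\circ$ to a nonzero morphism $Y'^\circ\to\Lambda^rR$, homogeneous of degree $-d$. This morphism extends to $Y'$. But $\C[Y']$ has no elements of negative degree, a contradiction.
\endproof

We recall the results on semistable sheaves which we need.

\begin{theorem}\label{bundles}
(i) Let $\mathcal F$ be a semistable reflexive sheaf on a normal projective variety $B$ of dimension at least $3$. Let $B'$ be a general hypersurface section of sufficiently large degree. Then $B'$ is normal, $\mathcal F|_{B'}$ is reflexive and semistable, and $H^0(B,\mathcal F)\to H^0(B',\mathcal F|_{B'})$ is surjective.

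(ii) A semistable vector bundle with $c_1=0$ on a smooth projective surface has $c_2\ge0$.

(iii) If in (ii) the surface is simply connected and $c_2=0$, then the bundle is trivial.
\end{theorem}

In (i), semistability is Flenner's restriction theorem \cite{F}; see \cite{HL}, Corollary 1.1.14 and Theorem 7.1.1. Surjectivity is the Enriques--Severi--Zariski vanishing $H^1(B,\mathcal F(-d))=0$ for $d\gg0$, which holds because $\mathcal F$ has depth at least $2$ at closed points. Part (ii) is Bogomolov's inequality (\cite{HL}, Theorem 3.4.1). In (iii), the bundle is an iterated extension of stable bundles with vanishing Chern classes (\cite{Si}, Theorem 2). These are flat by \cite{D}, hence trivial, and the extensions split since $H^1(\OO)=0$.

\begin{lemma}\label{trivial}
Assume $m\le m'$, where $m=\dim G$ and $m'=\dim G'$. Then $m=m'$ and the bundle $E$ is trivial.
\end{lemma}

{\bf Proof:} Let $\g_j'$ be the simple ideals of $\g'$. Apply Theorem \ref{bundles}(i) repeatedly to $\mathcal F_{V'}$ and the sheaves $\mathcal F_{\g_j'}$, until we reach a surface $S$. By the codimension bound and Bertini's theorem, $S$ is smooth and lies in $\PP^\circ$. It is a complete intersection in $\PP(U)$, so it is simply connected by the Lefschetz theorem. Put
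$$c(R)=\frac{c_2(E(R)|_S)}{\deg S},\qquad\mbox{so that}\qquad\frac{\mathrm{ch}_2(E(R)(k)|_S)}{\deg S}=\frac{k^2}{2}\dim R-c(R).$$
By Theorem \ref{bundles}(ii), $c(\g_j')\ge0$ for all $j$. The trace form of $R$ on $\bigoplus_j\g_j'$ is the sum of the Killing forms of the $\g_j'$, multiplied by $\ell_j(R)/\ell_j(\g_j')$. So Chern--Weil theory gives
\begin{equation}\label{cw}
c(R)=\sum_j\frac{\ell_j(R)}{\ell_j(\g_j')}\,c(\g_j').
\end{equation}

The $\C^*$-equivariant bundle $\pi^*TQ^\circ$ descends to a vector bundle $\mathcal T$ on $\PP^\circ$. We compute its class in $K$-theory from each of the two presentations of the quotient. Write $n=\dim V$ and $n'=\dim V'$.

Let $Y=V$. The fiber of $\pi^*TQ^\circ$ at $y$ is $V/\g y$, and the map $\xi\mapsto\xi y$ is linear in $y$. The same holds for $V'$. Thus
$$n[\OO(1)]-m[\OO]=[\mathcal T]=[E(V')(1)]-[E(\g')].$$
Comparing ranks and first Chern classes, we get $n=n'$ and $m=m'$. Comparing $\mathrm{ch}_2$, we then get $c(V')-c(\g')=0$.

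Let $Y=N$. The fiber at $y$ is now $\ker(d\mu_y)/\g y$. The map $d\mu_y:U\to\g^*$ is surjective and linear in $y$. Thus
$$2n[\OO(1)]-m[\OO]-m[\OO(2)]=[E(V'\oplus V'^*)(1)]-[E(\g')]-[E(\g'^*)(2)].$$
The ranks give $n-m=n'-m'$, and $\mathrm{ch}_2$ gives
$$n-2m=n'-2m'-2c(V')+2c(\g').$$

In both cases we have found that $2\big(c(V')-c(\g')\big)=m-m'$. By (\ref{cw}), this says
\begin{equation}\label{key}
2\sum_j\Big(\frac{\ell_j(V')}{\ell_j(\g_j')}-1\Big)c(\g_j')=m-m'\le0.
\end{equation}
The coefficients in (\ref{key}) are positive by Lemma \ref{index}. Hence $m=m'$ and all $c(\g_j')$ vanish. By (\ref{cw}) again, $c(V')=0$.

Now Theorem \ref{bundles}(iii) shows that $E(V')|_S$ is trivial. By the surjectivity in (i), a frame over $S$ extends to $n'$ sections of $E(V')$ over $\PP^\circ$. Their determinant is a nonzero regular function on $\PP^\circ$, hence a nonzero constant. So $E(V')$ is trivial.

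The bundle $E$ is a reduction of the frame bundle of $E(V')$ to $G_1'$. It therefore corresponds to a morphism $\PP^\circ\to GL(V')/G_1'$. The target is affine because $G_1'$ is reductive, so this morphism is constant. Thus $E$ is trivial.
\endproof

{\bf Proof of Theorems \ref{main}(a) and \ref{shell}:} Apply Lemma \ref{trivial} to $\phi$ if $m\le m'$, and to $\phi^{-1}$ otherwise. We get $m=m'$, so the lemma applies in both directions.

A section of $E$ is a morphism $\Phi:Y^\circ\to Y'^\circ$, homogeneous of degree one, with $\pi'\Phi=\phi\pi$. By Lemma \ref{basic} it is the restriction of a linear map $\Phi:U\to U'$, and $\Phi(Y)\subseteq Y'$. In the same way we get a linear map $\Psi:U'\to U$ lifting $\phi^{-1}$. By Lemma \ref{deck}, $\Psi\Phi\in G$ and $\Phi\Psi\in G'$. So $\Phi$ is invertible and $\Phi(Y)=Y'$.

For $g\in G$, the map $\Phi g\Phi^{-1}$ preserves $Y'$ and $\pi'$, so it belongs to $G'$ by Lemma \ref{deck}. By symmetry $\Phi G\Phi^{-1}=G'$. The last assertion of Theorem \ref{main}(a) now follows from Proposition \ref{filtration}.
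\endproof

{\bf Proof of Theorem \ref{main}(b):} We use the deformation argument of \cite{K} and \cite{S2}.

Let $H\subseteq G'$ be the stabilizer of a point on the closed orbit over $\phi(0)$. By the slice theorem, the germ of $Q(V')$ at $\phi(0)$ is the germ at the origin of the quotient of a $3$-large representation of $H$. So $G\cong H$ by part (a). Likewise $G'$ is isomorphic to a subgroup of $G$. Comparing dimensions and numbers of components gives $H=G'$. After translating $V'$ by a fixed vector we may assume that $\phi(0)=0$.

By Proposition \ref{filtration} and part (a), we may compose $\phi$ with an equivalence and assume that $(V,G)=(V',G')$, and that
$$\phi^*f=f+\mbox{terms of higher degree}$$
for every homogeneous invariant $f$. Put $\phi_t(z)=t^{-1}\cdot\phi(t\cdot z)$. The maps $\phi_t$ and their inverses extend holomorphically to $t=0$, where they are the identity. They preserve the smooth locus $Q^\circ$. So $\phi_t$ is the flow of a time-dependent holomorphic vector field on $Q^\circ$.

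Pull this field back to a holomorphic section of the quotient bundle $V/\g v$ over $\C\times V^\circ$. The complement of this set in $\C\times V$ has codimension at least $3$, so $H^1(\C\times V^\circ,\OO)=0$ by Scheja's theorem \cite{Sc}. Hence the section lifts to a $V$-valued holomorphic function. Averaging over a maximal compact subgroup gives a $G$-invariant time-dependent vector field on $V^\circ$ lifting the given one.

On a principal bundle, the flow of an invariant field exists as long as the flow on the base. At time $1$ we obtain an equivariant biholomorphism of $V^\circ$ over $\phi$. This map and its inverse extend to $V$ by Hartogs' theorem.
\endproof

{\bf Proof of Corollary \ref{real}:} Write $(S,K)=(S_x,K_x)$, and let $C\subseteq T^*S$ be the zero set of the real moment map. By the slice theorem, the germ in (i) is that of $S/K$ at the origin. By the symplectic normal form (\cite{SL}, \cite{BL}), the germ in (ii) is that of $C/K$, together with its Poisson structure. So (iv) implies (i) and (iii). Clearly (iii) implies (ii).

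Let $B$ denote $S$ or $C$. A germ $f$ of a smooth function on $B/K$ has an expansion
$$f(tv)\sim\sum_dt^df_d(v),\qquad v\in B,$$
where $f_d$ is the restriction of an invariant polynomial of degree $d$. We have $f_0=\dots=f_{d-1}=0$ if and only if $f=O(|v|^d)$. If $f\ge0$ and $f(0)=0$, then $f_1=0$, because $B=-B$.

Let $\psi$ be a diffeomorphism of germs $B/K\to B'/K'$. Apply the last observation to $|\psi(v)|^2$, and to the corresponding function for $\psi^{-1}$. It shows that $|\psi(v)|$ and $|v|$ are comparable. So $\psi^*$ preserves orders of vanishing. Hence it induces a graded isomorphism between the algebras of invariant polynomials restricted to $B'$ and to $B$.

Let $(V,G)$ be the complexification of $(S,K)$. For $B=S$ the complexified algebra is $\C[V]^G$. For $B=C$ it is $\C[N]^G$. Indeed $N$ is irreducible, and $C$ contains smooth real points of $N$, namely $(v,0)$ with $v\in S\cap V^\circ$, so $C$ is Zariski dense in $N$.

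By Theorem \ref{main}(a) or Theorem \ref{shell}, there is an isomorphism $\sigma:G\to G'$ under which $V\cong V'$ or $V\oplus V^*\cong V'\oplus V'^*$. Both $V$ and $V'$ are self-dual, so in either case their characters correspond. After composing $\sigma$ with an inner automorphism we have $\sigma(K)=K'$. Real representations of a compact group with the same character are isomorphic. Thus each of (i) and (ii) implies (iv).
\endproof

We finish by showing that the hypothesis of Theorem \ref{main} is sharp, using the classical duality of Grassmannians. Let $V_{k,l}$ be the space of $k\times(k+l)$ matrices with $G=SL_k$, where $k,l\ge2$. Its quotient is the affine cone over the Grassmannian of $k$-planes in $\C^{k+l}$. The matrices of rank $k-j$, $j\geq1$, have codimension $j(l+j)$ and stabilizers of dimension $jk-1$. So for $l\ge k$ the set in (\ref{L1}) has codimension $l+1$, and $V_{k,l}$ is $(l-k+2)$-large.

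The representation $V_{k,k}$ is $2$-large, and $\ell(V_{k,k})=2k=\ell(\mathfrak{sl}_k)$, so the coefficient in (\ref{key}) vanishes. The Hodge star is a graded automorphism of $Q(V_{k,k})$. If it had a lift as in Theorem \ref{main}(b), the linear part of the lift would normalize $SL_k$. It would then have the form $v\mapsto avb$, and would act on the Grassmannian through $GL_{2k}$. But the star takes the $k$-planes containing a given line to those contained in a hyperplane, which no element of $GL_{2k}$ does.

For $l>k$, the representation $V_{k,l}$ is $3$-large, and the star gives an isomorphism $Q(V_{k,l})\cong Q(V_{l,k})$ although the groups differ. So largeness must be assumed on both sides.

\end{document}
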